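\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{conjecture}{\bf Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\numberwithin{theorem}{section} \numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}
\title[An almost sharp reverse Minkowski theorem]
{An almost sharp reverse Minkowski theorem and theta constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Regev and Stephens-Davidowitz asked whether $\Z^n$ has the largest Gaussian
mass, at every scale, among the lattices of rank $n$ which have no sublattice
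of covolume less than one. For all ranks and all scales, we prove that this is
true up to a factor $1.012^n$, and that it is true after a dilation by
$\sqrt5/2=1.118\dots$. The proof uses no convex geometry. It combines the
duplication formula for theta constants with a correlation inequality on
$\F_2^n$ and a maximum principle.
\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

The geometry of numbers began with Minkowski's discovery that a lattice of
small covolume has many short vectors. The naive converse is false, because the
short vectors may all lie in a dense sublattice of smaller rank. More than a
century later, Dadush conjectured that dense sublattices are essentially the
only obstruction (see \cite{DR}). Regev and Stephens-Davidowitz \cite{RSD}
confirmed this in their {\it reverse Minkowski theorem}.

To state their result, let $L$ be a Euclidean lattice of rank $n\geq1$, and let
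$\det L$ be its covolume in its real span. The {\it Gaussian mass} of $L$ is the
theta series
\[
\Theta_L(y):=\sum_{v\in L}e^{-\pi y|v|^2}\qquad (y>0).
\]
We call $L$ {\it weakly stable} if $\det N\geq 1$ for every sublattice
$N\subseteq L$ of any rank, and {\it stable} if in addition $\det L=1$. For
example, every integral lattice is weakly stable. The reverse Minkowski theorem
says that a weakly stable lattice satisfies
\begin{equation}\label{RM}
\Theta_L(y)\leq \frac32\qquad\text{for } y\geq 100(\log n+2)^2.
\end{equation}
At the self-dual scale $y=1$, the results of \cite{RSD} give a bound of the form
$(C\log (2n))^{n/2}$, whereas $\Theta_{\Z^n}(1)=(1.0864\dots)^n$. Regev and
Stephens-Davidowitz asked whether $\Z^n$ is in fact extremal, and the affirmative
answer has come to be known as their conjecture.

\begin{conjecture}[Regev and Stephens-Davidowitz \cite{RSD, RSDint}]
If $L$ is a weakly stable lattice of rank $n$, then
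$\Theta_L(y)\leq\Theta_{\Z^n}(y)$ for every $y>0$.
\end{conjecture}

For stable lattices they verified it when $y$ is very large or very small in
terms of $n$. Together with Eisenberg \cite{ERSD}, they proved the analogous
statement for the Epstein zeta function. Both proofs rule out local maxima in
the interior of the set of stable lattices. This cannot be done at every scale,
since such maxima exist in rank $32$ \cite{HMTVZ}.

More recently, Kominers established the conjecture for integral unimodular
lattices of rank at most $32$ \cite{K1}, and for the lattices of binary self-dual
codes \cite{K2}. Shi, Dai and Sol\'e \cite{SDS} treated extremal unimodular
lattices. For general lattices, the closest work to ours is that of Letwin, Reis
and Rothvoss \cite{LRR}. They characterize weak stability, up to a universal
dilation, by means of strongly log-concave densities, and they deduce reverse
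Minkowski inequalities from this characterization.

Here we are concerned with the true size of the constants. Our main result
compares an arbitrary weakly stable lattice directly with $\Z^n$.

\begin{theorem}\label{Main}
If $L$ is a weakly stable lattice of rank $n$, then for every $y>0$ we have
\[
\Theta_L(y)^2\ \leq\ \Theta_{\Z^n}\!\left(\frac{4y}{5}\right)\,
\Theta_{\Z^n}\!\left(\frac{5y}{4}\right).
\]
\end{theorem}

\begin{corollary}\label{Cor}
If $L$ is a weakly stable lattice of rank $n$, then the following are true.
\begin{enumerate}
\item For every $y>0$, we have $\Theta_L(y)\leq 1.012^n\,\Theta_{\Z^n}(y)$.
\item For every $y>0$, we have
$\Theta_{\frac{\sqrt5}{2}L}(y)\leq\Theta_{\Z^n}(y)$.
\item If $y\geq\frac{5}{4\pi}\log(5n)$, then $\Theta_L(y)\leq 3/2$.
\end{enumerate}
\end{corollary}

Part (3) should be compared with (\ref{RM}). For $\Z^n$ itself, the conclusion
requires $y\geq\frac1\pi\log(4n)$.

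\begin{remark}
We do not prove the conjecture itself, which amounts to replacing $1.012$ by $1$
in part (1). The last example in Section~\ref{Proofs} shows where the loss
occurs. To our knowledge, no bound of comparable accuracy was available near
$y=1$ in large rank, even for integral unimodular lattices.
\end{remark}

The method applies to all lattices, and it gives a slightly better constant at
$y=1$. The quantity $\log\Theta_L(1)$ is the invariant $h^0_\theta(L)$ of Arakelov
geometry (see \cite{Bost}). We determine it, in terms of covolumes alone, up to
an error of less than $0.093\,n$.

\begin{theorem}\label{Second}
Let $L$ be any lattice of rank $n$, and let $M(L)$ be the maximum of
$1/\det N$ over all sublattices $N\subseteq L$, where $\det\{0\}:=1$. Then we have
\[
M(L)\ \leq\ \Theta_L(1)\ \leq\ 1.0974^n\,M(L).
\]
\end{theorem}

The lower bound is classical. The lattice $\Z^n$ shows that $1.0974$ cannot be
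replaced by $1.0864$.

The proofs begin with the duplication formula, which writes $\Theta_L(1)^2$ as a
sum of squares of theta constants indexed by $L/2L$. We bound this sum by the
Gaussian masses of three lattices which lie between $\sqrt2L$ and $L/\sqrt2$.
The resulting inequality plays the role of a sub-mean value property on the
space of lattices. It compares lattices which are far apart, and so local maxima
cause no difficulty.

Several ingredients have a history. The plan of maximizing over stable lattices,
with an induction on the rank for the others, comes from Shapira and Weiss
\cite{SW} and from \cite{RSD}. Regev and Stephens-Davidowitz \cite{RSDgauss} had
already derived inequalities for lattice Gaussians from the duplication formula,
and the positivity we use is the one behind Ginibre's proof of the Griffiths
inequalities \cite{Gin}. Driving a function to a subgroup by squaring and
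convolving is a form of Ar\i kan's polarization \cite{Ari, AT}, and an extremal
argument of a similar kind appears in the proof of Marton's conjecture
\cite{GGMT}.

Here is the plan of the paper. Section~\ref{Lattices} collects what we need
about slopes and theta constants, and Section~\ref{Ginibre} contains the
inequality on $\F_2^n$. In Section~\ref{Max} we prove the maximum principle,
which reduces both theorems to a criterion in one real variable (see
Theorem~\ref{Criterion}). The estimates for Jacobi's theta functions which are
needed to check it are in Section~\ref{Estimates}. Section~\ref{Proofs} completes
the proofs and offers some numerical examples.

\section{Slopes and theta constants}\label{Lattices}

For a discrete subset $A$ of a Euclidean space, we write
$\rho(A):=\sum_{v\in A}e^{-\pi|v|^2}$, so that $\Theta_L(y)=\rho(\sqrt y\,L)$.
Throughout, we let
\[
\ell:=\log\sqrt2 .
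\]

\subsection{The canonical polygon}
Poisson summation gives
\begin{equation}\label{Poisson}
\rho(L)=\frac{\rho(L^*)}{\det L},
\end{equation}
where $L^*$ is the dual lattice, and it also gives $\rho(L+x)\leq\rho(L)$ for
all $x$. If $N\subseteq L$ is a primitive sublattice, then we identify $L/N$ with
the projection of $L$ to the orthogonal complement of $N$. Summing over the
cosets of $N$, we obtain
\begin{equation}\label{Subadd}
\rho(L)\leq\rho(N)\,\rho(L/N).
\end{equation}

The {\it degree} of a lattice is $\deg L:=-\log\det L$. The {\it canonical polygon}
of $L$ is the least concave function $P_L$ on $[0,n]$ for which
$P_L(\rk N)\geq\deg N$ for all sublattices $N\subseteq L$. It satisfies
$P_L(0)=0$ and $P_L(n)=\deg L$, and each of its vertices comes from a sublattice.
The {\it slopes} of $L$ are the numbers
\[
\mu_i(L):=P_L(i)-P_L(i-1)\qquad(1\leq i\leq n).
\]
They do not increase with $i$, and $\mu_i(e^{-t}L)=\mu_i(L)+t$. The lattice $L$
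is weakly stable exactly when $\mu_1(L)\leq 0$, and in general we have
\begin{equation}\label{ML}
\log M(L)=\max P_L=\sum_{i=1}^n\max(\mu_i(L),0).
\end{equation}
We say that $L$ is {\it semistable of slope $t$} if all of its slopes equal $t$,
which means that $e^tL$ is stable.

The first of the following two facts is due to Stuhler \cite{Stu} and Grayson
\cite{Gra}, and the second follows from Mahler's compactness criterion. Both are
also explained in \cite[Section 2]{RSD}.

\begin{fact}\label{HN}
If $L$ is not semistable, then it has a primitive sublattice $N$, with
$0<\rk N<n$, such that the slopes of $L$ are the slopes of $N$ followed by the
slopes of $L/N$.
\end{fact}

\begin{fact}\label{Compact}
The stable lattices of rank $n$ in $\R^n$ form a compact set.
\end{fact}

We require one observation about the lattices between $\sqrt2L$ and $L/\sqrt2$.

\begin{lemma}\label{Between}
Suppose that $L$ is semistable of rank $n$ and slope $t$, and that
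$\sqrt2L\subseteq L'\subseteq L/\sqrt2$ with $[L':\sqrt2L]=2^d$. Then every convex
function $U:\R\to\R$ satisfies
\[
\sum_{i=1}^nU(\mu_i(L'))\leq(n-d)\,U(t-\ell)+d\,U(t+\ell).
\]
\end{lemma}

\begin{proof}
Let $N\subseteq L'$ have rank $k$. Since $N\subseteq L/\sqrt2$, we have
$\deg N\leq k(t+\ell)$, and so $\mu_1(L')\leq t+\ell$. Since $N\cap\sqrt2L$ has
index at most $2^d$ in $N$, we also have
\[
\deg N\leq k(t-\ell)+2\ell d,
\]
with equality for $N=L'$. This gives $\mu_n(L')\geq t-\ell$. Therefore the slopes
of $L'$ lie in $[t-\ell,t+\ell]$, and their sum is $n(t-\ell)+2\ell d$. Now bound
$U$ by its chord over this interval.
\end{proof}

\subsection{The duplication formula}
The second order theta constants of $L$ are the numbers
\begin{equation}\label{F}
F_L(c):=\sum_{u\in c}e^{-\pi|u|^2/2}\qquad(c\in L/2L).
\end{equation}
We use Riemann's duplication formula in the following form.

\begin{lemma}\label{Dup}
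For every $s\in L/2L$ and every character $\chi$ of $L/2L$, we have
\[
\sum_{c\in L/2L}\chi(c)\,F_L(c)\,F_L(c+s)\geq0 .
\]
Moreover, we have $\sum_cF_L(c)^2=\rho(L)^2$.
\end{lemma}

\begin{proof}
Lift $s$ to $L$, and write $\chi(u)=e^{2\pi i\,\xi\cdot u}$ with $\xi\in\frac12L^*$.
The map $(p,q)\mapsto(u,v)=(p+q,p-q)$ is a bijection from $(L+s/2)^2$ onto the set
of pairs $(u,v)\in L^2$ with $u-v\equiv s\pmod{2L}$. Since
$|u|^2+|v|^2=2|p|^2+2|q|^2$, the sum in question equals
\[
\Bigg(\sum_{p\in L+s/2}e^{2\pi i\,\xi\cdot p}\,e^{-\pi|p|^2}\Bigg)^2 .
\]
The inner sum is real, because $L+s/2$ is symmetric about the origin. The second
claim is the case $s=0$ and $\xi=0$.
\end{proof}

\section{Ginibre functions}\label{Ginibre}

In this section we study the functions on a finite $\F_2$-vector space $G$ which
have the positivity property in Lemma~\ref{Dup}.

\subsection{Definitions and first properties}
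For real functions $f,g$ on $G$, a subset $A\subseteq G$, and a character
$\chi:G\to\{\pm1\}$, we put
\begin{gather*}
f(A):=\sum_{c\in A}f(c),\qquad \langle f,g\rangle:=\sum_{c\in G}f(c)g(c),\\
\widehat f(\chi):=\langle f,\chi\rangle,\qquad (f*g)(s):=\sum_{c\in G}f(c)g(c+s).
\end{gather*}
Recall that $f$ is {\it positive definite} if $\widehat f\geq0$. Such a function
attains its maximum at $0$. Sums, products and convolutions of positive definite
functions are positive definite, and the inner product of two of them is
non-negative. For $s\in G$, we let
\[
f_s(c):=f(c)f(c+s).
\]

\begin{definition}
A function $f:G\to[0,\infty)$ is a {\rm Ginibre function} if $f(0)=1$ and $f_s$ is
positive definite for every $s\in G$.
\end{definition}

By Lemma~\ref{Dup}, the function $F_L/F_L(0)$ is a Ginibre function on $L/2L$.

\begin{lemma}\label{Basic}
If $f$ is a Ginibre function, then the following are true.
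\begin{enumerate}
\item We have $f\leq1$, and $f(b)f(c)\leq f(b+c)$ for all $b,c\in G$.
\item The function $f$ is positive definite.
\item Both $f^-:=f^2$ and $f^+:=(f*f)/\langle f,f\rangle$ are Ginibre functions, and
\[
f^-(G)\,f^+(G)=f(G)^2 .
\]
\end{enumerate}
In particular, the Ginibre functions on $G$ form a compact set.
\end{lemma}

\begin{proof}
The inequalities in (1) are $f_0(c)\leq f_0(0)$ and $f_{b+c}(b)\leq f_{b+c}(0)$.
Part (2) follows from $\sum_sf_s=f(G)\,f$. For (3), we note that $f^\pm(0)=1$ and
that
\[
(f^2)_s=(f_s)^2,\qquad (f*f)_s=\sum_{u\in G}f_u*f_{u+s}.
\]
Indeed, both sides of the second identity take the value
\[
\sum_{b,u\in G}f(b)\,f(b+u)\,f(b+c)\,f(b+c+u+s)
\]
at $c$. We also have $f^-(G)=\langle f,f\rangle$ and $(f*f)(G)=f(G)^2$. Finally,
the defining conditions are closed, and so (1) gives compactness.
\end{proof}

\subsection{A correlation inequality}

\begin{lemma}\label{PD}
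If $g$ is a Ginibre function and $s\in G$, then the function
\[
(g*g)(s)\cdot g^2-\langle g,g\rangle\cdot g_s
\]
is positive definite.
\end{lemma}

\begin{proof}
Its Fourier coefficient at $\chi$ is
\[
\sum_{b,c\in G}\big(\chi(b)-\chi(c)\big)\,g(b)^2\,g(c)\,g(c+s).
\]
If we put $c=b+u$, then $g(b)^2g(c)g(c+s)=g_u(b)\,g_{u+s}(b)$, and the sum becomes
\[
\sum_{u\in G}\big(1-\chi(u)\big)\,\widehat{g_u\,g_{u+s}}(\chi).
\]
Every term is non-negative.
\end{proof}

\begin{proposition}\label{Corr}
If $f$ and $g$ are Ginibre functions on $G$, then
\[
\langle f,g\rangle^2\leq\langle f,g^-\rangle\,\langle f,g^+\rangle .
\]
\end{proposition}

\begin{proof}
Take the inner product of the function in Lemma~\ref{PD} with the positive
definite function $f_s$, and sum over $s$. Since
$\sum_s\langle f_s,g_s\rangle=\langle f,g\rangle^2$, we obtain
\begin{equation}\label{Exact}
\langle g,g\rangle\,\langle f,g\rangle^2
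\leq\sum_{s\in G}(g*g)(s)\,\langle f_s,g^2\rangle
=\sum_{c\in G}f(c)\,g(c)^2\,(f*g*g)(c).
\end{equation}
By Lemma~\ref{Basic} (2), the function $f*g*g$ is positive definite, and so
\begin{equation}\label{Loss}
(f*g*g)(c)\leq(f*g*g)(0)=\langle g,g\rangle\,\langle f,g^+\rangle .
\end{equation}
Inserting (\ref{Loss}) into (\ref{Exact}) gives the claim.
\end{proof}

\subsection{Polarization to a subgroup}

\begin{theorem}\label{Polar}
If $f$ is a Ginibre function on $G$ and $a\in\R$, then there is a subgroup
$W\subseteq G$ for which
\[
\frac{\langle f,f\rangle}{f(G)^a}\leq\frac{f(W)}{|W|^a}.
\]
\end{theorem}

\begin{proof}
The function $J(g):=\langle f,g\rangle/g(G)^a$ is positive and continuous on the
compact set of Ginibre functions. Among its maximizers, choose $g$ with $g(G)$
minimal. Proposition~\ref{Corr} and Lemma~\ref{Basic} (3) give
\[
J(g)^2\leq J(g^-)\,J(g^+),
\]
and so $g^-=g^2$ is a maximizer too. Since $g^2\leq g$, the choice of $g$ forces
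$g^2=g$. Hence $g$ is the indicator function of a set $W$ containing $0$, and $W$
is closed under addition by Lemma~\ref{Basic} (1). The assertion is the inequality
$J(f)\leq J(g)$.
\end{proof}

\section{The maximum principle}\label{Max}

\subsection{A doubling inequality}
For theta constants, Theorem~\ref{Polar} takes the following form.

\begin{theorem}\label{Doubling}
For every lattice $L$ and every $a\in\R$, there is a lattice $L'$ with
$\sqrt2L\subseteq L'\subseteq L/\sqrt2$ for which
\[
\rho(L)^2\ \leq\ \rho(\sqrt2L)^{1-a}\;\rho(L/\sqrt2)^{a}\;
\frac{\rho(L')}{[L':\sqrt2L]^{a}}.
\]
\end{theorem}

\begin{proof}
Let $W$ be the subgroup which Theorem~\ref{Polar} provides for $G=L/2L$ and
$f=F_L/F_L(0)$. Clearing denominators gives
\[
\langle F_L,F_L\rangle\leq F_L(0)^{1-a}\,F_L(G)^a\,F_L(W)\,|W|^{-a}.
\]
The left side is $\rho(L)^2$ by Lemma~\ref{Dup}. Let $L'$ be the lattice of vectors
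$u/\sqrt2$ for which $u\in L$ reduces to an element of $W$. By (\ref{F}), we have
\[
F_L(0)=\rho(\sqrt2L),\qquad F_L(G)=\rho(L/\sqrt2),\qquad F_L(W)=\rho(L'),
\]
and clearly $[L':\sqrt2L]=|W|$.
\end{proof}

\subsection{A criterion in one variable}

\begin{definition}\label{Adm}
A convex function $U:\R\to(0,\infty)$ is {\rm admissible} if it satisfies the
following conditions.
\begin{enumerate}
\item We have $U(t)=t+U(-t)$ for all $t$, and $U(t)\to0$ as $t\to-\infty$.
\item For all $t$ we have $d_U(t)\geq a_U(t)^2$, where
\[
d_U(t):=\frac{U(t)-U(t-\ell)}{\ell},\qquad
a_U(t):=\frac{U(t+\ell)-U(t-\ell)}{2\ell}.
\]
\end{enumerate}
\end{definition}

\noindent{\it Two remarks.}

\smallskip\noindent
1) A positive convex function which tends to $0$ at $-\infty$ is strictly
increasing. By (1), the function $U(t)-t$ is then strictly decreasing, and so
$0<a_U(t)<1$.

\smallskip\noindent
2) Condition (1) gives $a_U(-t)=1-a_U(t)$ and $d_U(-t)=1-2a_U(t)+d_U(t)$. Hence
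$d_U-a_U^2$ is an even function, and it is enough to check (2) for $t\leq0$.

\begin{theorem}\label{Criterion}
If $U$ is admissible, then every lattice $L$ of rank $n$ satisfies
\[
\log\rho(L)\leq\sum_{i=1}^nU(\mu_i(L)).
\]
\end{theorem}

\begin{proof}
Let $\Phi(L):=\log\rho(L)-\sum_iU(\mu_i(L))$. We prove that $\Phi\leq0$ by induction
on $n$, the case $n=0$ being trivial. If $L$ has rank $n$ and is not semistable,
then Fact~\ref{HN}, (\ref{Subadd}) and the induction hypothesis give
\[
\Phi(L)\leq\Phi(N)+\Phi(L/N)\leq0 .
\]

The semistable lattices are the lattices $e^{-t}L_0$ with $t\in\R$ and $L_0$
stable. By (\ref{Poisson}) and Definition~\ref{Adm} (1), we have
\[
\Phi(e^{-t}L_0)=\log\rho(e^{-t}L_0)-nU(t)=\log\rho(e^{t}L_0^*)-nU(-t).
\]
This is a continuous function of $(t,L_0)$. As $r\to\infty$, both $\rho(rL_0)$ and
$\rho(rL_0^*)$ decrease to $1$. The convergence is uniform in $L_0$ by
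Fact~\ref{Compact} and Dini's theorem. Therefore $\Phi(e^{-t}L_0)\to0$ uniformly as
$|t|\to\infty$.

Suppose that $\Phi$ takes a positive value in rank $n$. Then its supremum $\delta$
over all lattices of rank $n$ is attained, and the maximizers form a compact set
of pairs $(t,L_0)$. Choose a maximizer $L$ whose slope $t$ is minimal. Since
$\sqrt2L$ is semistable of slope $t-\ell$, we have
\begin{equation}\label{Strict}
\Phi(\sqrt2L)<\delta .
\end{equation}

Apply Theorem~\ref{Doubling} with $a=a_U(t)$, and write
$[L':\sqrt2L]=2^d=e^{2\ell d}$. Using $U(t+\ell)=U(t-\ell)+2\ell a$ and
Lemma~\ref{Between}, we find that
\begin{align*}
\log\rho(\sqrt2L)&=\Phi(\sqrt2L)+nU(t-\ell),\\
\log\rho(L/\sqrt2)&\leq\delta+nU(t-\ell)+2\ell an,\\
\log\rho(L')-2\ell ad&\leq\delta+nU(t-\ell).
\end{align*}
We add these with the positive weights $1-a$, $a$ and $1$. By
Theorem~\ref{Doubling} and (\ref{Strict}), the result is
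\[
2\delta+2nU(t)=2\log\rho(L)<2\delta+2n\big(U(t-\ell)+\ell a^2\big).
\]
This says that $d_U(t)<a_U(t)^2$, which contradicts admissibility.
\end{proof}

\section{Some estimates for Jacobi's theta functions}\label{Estimates}

With $q:=e^{-\pi y}$, we write
\[
\vartheta_2(y):=\sum_{m\in\Z}q^{(m+1/2)^2},\quad
\vartheta_3(y):=\sum_{m\in\Z}q^{m^2},\quad
\vartheta_4(y):=\sum_{m\in\Z}(-1)^mq^{m^2}.
\]
Thus $\Theta_{\Z^n}=\vartheta_3^n$. We shall use the classical identities (for
example, see \cite[Chapters 2 and 3]{BB})
\begin{gather}
\vartheta_3(1/y)=\sqrt y\,\vartheta_3(y),\qquad
\vartheta_4(y)=\prod_{m\geq1}\frac{1-q^m}{1+q^m},\label{J1}\\
\vartheta_3(y/2)=\vartheta_3(2y)+\vartheta_2(2y),\qquad
\vartheta_3(y)^2=\vartheta_3(2y)^2+\vartheta_2(2y)^2,\label{J2}\\
\frac{d}{dy}\log\frac{\vartheta_2(y)}{\vartheta_3(y)}=-\frac\pi4\,\vartheta_4(y)^4 .
\label{J3}
\end{gather}
Let $U_0(t):=\log\vartheta_3(e^{-2t})$, and define
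\[
\alpha(y):=\log_2\left(1+\frac{\vartheta_2(2y)}{\vartheta_3(2y)}\right),\qquad
D(a):=\log_2\big(1+(2^a-1)^2\big).
\]
By (\ref{J1}), the function $U_0$ satisfies Definition~\ref{Adm} (1). If
$y=e^{-2t}$, then (\ref{J2}) says that
\begin{equation}\label{U0}
a_{U_0}(t)=\alpha(y),\qquad d_{U_0}(t)=D(\alpha(y)).
\end{equation}
In particular, we have $\alpha(1)=1/2$.

\subsection{The second derivative}

\begin{lemma}\label{Curv}
For all $y>0$, the function $K(y):=\big(y\frac{d}{dy}\big)^2\log\vartheta_3(y)$
satisfies $0<K(y)<0.475$. In particular, $U_0$ is convex.
\end{lemma}

\begin{proof}
By (\ref{J1}) we have $K(y)=K(1/y)$, and so we may assume that $z:=\pi y\geq\pi$.
Let $E:=zm^2$, and let $\mathbf E$ denote the mean over $m\in\Z$ with the weights
$e^{-E}/\vartheta_3(y)$. Then
\[
K=\mathbf E(E^2-E)-(\mathbf EE)^2 .
\]
We have $E^2-E\geq E^2/2$, and the Cauchy--Schwarz inequality gives
$(\mathbf EE)^2\leq(1-1/\vartheta_3(y))\,\mathbf E(E^2)$. Since $\vartheta_3(y)<2$,
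it follows that $K>0$.

For the upper bound, we use $\mathbf EE\geq2qz/(1+2q)$ and
$\sum_{|m|\geq2}E^2e^{-E}<0.0012$ to obtain
\[
K<K_0(z)+0.0012,\qquad K_0(z):=\frac{2qz(z-1-2q)}{(1+2q)^2},\qquad q=e^{-z}.
\]
The logarithmic derivative of $K_0$ is
\[
-1+\frac1z+\frac{1+2q}{z-1-2q}+\frac{4q}{1+2q}.
\]
This is decreasing in $z$. It is less than $0.007$ at $z=\pi$, and it is negative
at $z=3.2$. Since $K_0(\pi)<0.4728$, we conclude that $K_0<0.4731$ on
$[\pi,\infty)$.
\end{proof}

\subsection{The function $D$}

\begin{lemma}\label{Dlemma}
For $0\leq a\leq1$, we have $D(a)\geq a^2-\frac7{20}\,a^2(1-a)^2$.
\end{lemma}

\begin{proof}
Let $\lambda:=\log2$ and $w:=a(1-a)\in[0,\frac14]$, and put
\[
\gamma:=3-2^a-2^{1-a},\qquad v:=\lambda\left(w+\tfrac7{20}w^2\right).
\]
Since $D(a)=a+\log_2(1-\gamma)$ and $a^2=a-w$, the claim is that
$\gamma\leq1-e^{-v}$.

We have $\gamma=3-2\sqrt2\cosh z$, where $z^2=\lambda^2(\frac14-w)$, and so
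\[
\frac{d\gamma}{dw}=\sqrt2\,\lambda^2\,\frac{\sinh z}{z}.
\]
At $w=0$ we have $\gamma=0$ and $d\gamma/dw=\lambda$. As a function of $z^2$, the
quotient $\sinh z/z$ has derivative at least $1/6$. Therefore
\[
\gamma\leq\lambda w-\frac{\sqrt2\,\lambda^4}{12}\,w^2\leq\lambda w-0.027\,w^2 .
\]
On the other hand, we have $v^3\geq\lambda^3(w^3+1.05\,w^4)$ and $v\leq0.754\,w$,
which give
\begin{align*}
1-e^{-v}&\geq v-\frac{v^2}2+\frac{v^3}6-\frac{v^4}{24}\\
&\geq\lambda w+0.0023\,w^2-0.1127\,w^3+0.015\,w^4\ \geq\ \lambda w-0.026\,w^2 .
\qedhere
\end{align*}
\end{proof}

\subsection{Comparison of two scales}
For $y\geq1$, we now let
\[
p=p(y):=\alpha(4y/5),\qquad r=r(y):=\frac{\alpha(5y/4)}{\alpha(4y/5)}.
\]

\begin{lemma}\label{Ratio}
For $y\geq1$, we have $0<p<0.65$ and $0<r\leq0.15+0.65\,p$.
\end{lemma}

\begin{proof}
The product in (\ref{J1}) shows that $\vartheta_4$ is positive and increasing. By
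(\ref{J3}), the function $\log(\vartheta_2/\vartheta_3)$ is therefore decreasing
and concave. The function $\xi\mapsto\log\log(1+e^\xi)$ is increasing and concave,
because its derivative is $x/((1+x)\log(1+x))$ with $x=e^\xi$. Hence
$\varphi:=\log\alpha$ is decreasing and concave.

It follows that $p(y)$ is decreasing. The function $C(y):=r\,p^{-9/16}$ is
non-increasing, since
\[
\frac{d}{dy}\log C(y)=\frac54\Big(\varphi'(5y/4)-\varphi'(4y/5)\Big)\leq0 .
\]
We need three values, which we give rounded to four decimal places.
\begin{center}
\medskip
\begin{tabular}{|c||c|c|c|}
\hline
$y$ & $\alpha(4y/5)$ & $\alpha(5y/4)$ & $C(y)$\\
\hline
$1$   & $0.6433$ & $0.3567$ & $0.7107$\\
$9/8$ & $0.5686$ & $0.2864$ & $0.6919$\\
$5/4$ & $1/2$    & $0.2287$ & $0.6756$\\
\hline
\end{tabular}
\medskip
\end{center}
The first row shows that $p<0.65$. It remains to prove that $C(y)\leq\kappa(p(y))$,
where $\kappa(p):=(0.15+0.65p)\,p^{-9/16}$. The function $\kappa$ has its minimum at
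$p=27/91$, and it increases to the right of this point. Thus we have
\begin{align*}
C(y)&<0.711<0.713<\kappa(0.568)\leq\kappa(p)&&\text{for }1\leq y\leq9/8,\\
C(y)&<0.692<0.701<\kappa(1/2)\leq\kappa(p)&&\text{for }9/8\leq y\leq5/4,\\
C(y)&<0.676<0.679<\kappa(27/91)\leq\kappa(p)&&\text{for }y\geq5/4.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{Poly}
If $0\leq p\leq0.65$ and $0\leq r\leq0.15+0.65\,p$, then
\[
(1-r)^2-0.7\,(1-p)^2\ \geq\ 0.7\,r^2(1-rp)^2 .
\]
\end{lemma}

\begin{proof}
In this range we have $r<1$ and $rp<1/2$, so that the left side decreases with $r$
and the right side increases. We may therefore take $r=0.15+0.65p$. The claim is
then that $Q\geq0.7R^2$, where
\begin{align*}
Q(p)&:=0.0225+0.295\,p-0.2775\,p^2,\\
R(p)&:=r(1-rp)=0.15+0.6275\,p-0.195\,p^2-0.4225\,p^3 .
\end{align*}
Both functions are concave on $[0,0.65]$, and $R$ is positive there. The tangents
to $R$ at $0.2$ and at $0.55$ show that $R\leq0.165+0.5p$ and $R\leq0.37$ on this
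interval. We have
\[
Q(0)=0.0225,\qquad Q(0.4)=0.0961,\qquad Q(0.65)>0.097 .
\]
The concave function $Q-0.7(0.165+0.5p)^2$ is positive at $0$ and at $0.4$, which
settles the interval $[0,0.4]$. On $[0.4,0.65]$ we have
$Q\geq0.0961>0.7\cdot0.37^2$.
\end{proof}

\section{Proofs of the theorems and numerical examples}\label{Proofs}

We now exhibit two admissible functions, one for each theorem.

\subsection{Proof of Theorem~\ref{Main}}
Define $\sigma$ by $e^{2\sigma}=5/4$, and let
\[
U(t):=\frac{U_0(t+\sigma)+U_0(t-\sigma)}2
=\frac12\log\Big(\vartheta_3(4y/5)\,\vartheta_3(5y/4)\Big),\qquad y=e^{-2t}.
\]
This function is positive, it is convex by Lemma~\ref{Curv}, and it inherits
Definition~\ref{Adm} (1) from $U_0$. To check condition (2) we may assume that
$t\leq0$, so that $y\geq1$. By (\ref{U0}), we have
\[
a_U(t)=\frac{p+rp}2,\qquad d_U(t)=\frac{D(p)+D(rp)}2 .
\]
Lemma~\ref{Dlemma} then gives
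\[
d_U(t)-a_U(t)^2\ \geq\ \frac{p^2}{4}\Big((1-r)^2-0.7\,(1-p)^2-0.7\,r^2(1-rp)^2\Big),
\]
and this is non-negative by Lemmas~\ref{Ratio} and \ref{Poly}. Hence $U$ is
admissible.

Now let $L$ be weakly stable, and let $y=e^{-2t}$ be any positive number. All of
the slopes of $\sqrt y\,L$ are at most $t$. Since $U$ is increasing,
Theorem~\ref{Criterion} gives $\log\Theta_L(y)\leq nU(t)$, which is the desired
inequality. \qed

\subsection{Proof of Corollary~\ref{Cor}}
Lemma~\ref{Curv} and Taylor's formula in the variable $\log y$ give
\[
U(t)-U_0(t)\leq\frac{0.475}{2}\,\log^2(5/4)<0.01183<\log1.012,
\]
which proves (1). Since $\vartheta_3$ is decreasing, Theorem~\ref{Main} also gives
$\Theta_L(y)\leq\vartheta_3(4y/5)^n$, and this is (2). For (3), note that
$\sum_mq^{m^2}\leq1+2q+2q^2\leq e^{2q}$ when $0<q\leq1/2$. With
$q=e^{-4\pi y/5}\leq1/(5n)$, we obtain $\Theta_L(y)\leq e^{2/5}<3/2$. \qed

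\subsection{Proof of Theorem~\ref{Second}}
By (\ref{Poisson}), every sublattice $N$ satisfies $\rho(L)\geq\rho(N)\geq1/\det N$.
This is the lower bound.

For the upper bound, define
\[
b_0:=\frac12,\qquad b_{k+1}:=1-\sqrt{1-b_k^2}.
\]
Then $0<b_{k+1}\leq b_k^2$ and $b_k^2+b_{k+1}^2=2b_{k+1}$. On $(-\infty,0]$, let $V$
be the continuous function which has slope $b_k^2$ on $[-(k+1)\ell,-k\ell]$ and
which tends to $0$ at $-\infty$. Extend it to $\R$ by $V(t)=t+V(-t)$. Its slopes
on the two sides of $0$ are $1/4$ and $3/4$, and so $V$ is positive and convex.

For $k\geq0$ we have $a_V(-k\ell)=b_k$ and $d_V(-k\ell)=b_k^2$. Between consecutive
multiples of $\ell$, both $a_V$ and $d_V$ are affine. The function $d_V-a_V^2$ is
therefore concave on each such interval and vanishes at its endpoints. Hence $V$
is admissible.

Since $V(t)-\max(t,0)=V(-|t|)\leq V(0)$, Theorem~\ref{Criterion} and (\ref{ML}) give
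\[
\log\Theta_L(1)\leq\log M(L)+nV(0).
\]
Finally, we have $b_1^2=0.017949\dots$ and $b_2^2=0.000081\dots$, and so
\[
V(0)=\ell\sum_{k\geq0}b_k^2=0.09289\ldots<\log1.0974 .
\]
This completes the argument. \qed

\subsection{Examples}

\begin{example}
The table compares the conjectured maximum of $\Theta_L(y)^{1/n}$ with the bound
in Theorem~\ref{Main}. By (\ref{J1}), the ratio is the same at $y$ and at $1/y$.
\begin{center}
\medskip
\begin{tabular}{|c||c|c|c|}
\hline
$y$ & $\vartheta_3(y)$ & Theorem~\ref{Main} & ratio\\
\hline
$1$   & $1.08643$ & $1.09904$ & $1.0116$\\
$3/2$ & $1.01797$ & $1.02562$ & $1.0075$\\
$2$   & $1.00373$ & $1.00693$ & $1.0032$\\
$3$   & $1.00016$ & $1.00054$ & $1.0004$\\
\hline
\end{tabular}
\medskip
\end{center}
\end{example}

\begin{example}
If $8\mid n$, then the even unimodular lattice $D_n^+$ has theta series
$\frac12(\vartheta_2^n+\vartheta_3^n+\vartheta_4^n)$, whose $n$th root tends to
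$\vartheta_3$. The table therefore determines the largest exponential growth rate
of $\Theta_L(y)$ to within $1.2$ percent, even when $L$ is restricted to even
unimodular lattices.
\end{example}

\begin{example}
Let $G=\F_2$, and let $f(1)=x$ and $g(1)=z$ with $0\leq x,z\leq1$. Both sides of
(\ref{Exact}) equal $(1+z^2)(1+xz)^2$. It follows that (\ref{Exact}) is an equality
for the theta constants of $\Z^n$, and that the loss enters with (\ref{Loss}). Its
effect is that Definition~\ref{Adm} asks for $a^2$, whereas $U_0$ supplies $D(a)$.
At $y=1$ these numbers are $1/4$ and $\log_2(4-2\sqrt2)=0.2284\dots$. Thus $U_0$
narrowly fails to be admissible.
\end{example}

\end{document}
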